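\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,booktabs,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\setlist[enumerate]{label=(\alph*)}
\def\R{\mathbb R}\def\B{\mathbb B}\def\P{\mathrm P}\def\E{\mathrm E}
\def\sL{\mathsf L}\def\sN{\mathsf N}\def\sQ{\mathsf Q}\def\cN{\mathcal N}
\def\one{\mathbf 1}\def\bx{\mathbf x}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\par\nopagebreak}

\begin{document}
\title{\LARGE High dimension repairs the bootstrap for cube-root estimators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Efron's bootstrap is inconsistent for cube-root estimators in fixed dimension. We prove that when the dimension $p$ diverges and $p/n\to0$, the failure reduces to a shift and one universal constant. Centered at its median and divided by $2^{4/3}3^{-1/2}\cos(2\pi/9)\approx1.1145$, the bootstrap distribution is consistent for every contrast in a subspace of dimension $p-o(p)$. No bandwidth or nuisance estimate is needed, the covariates may be non-Gaussian, and the form of heteroskedasticity is unrestricted. The bootstrap median is itself a better estimator, with $34.5\%$ of the original asymptotic variance. Within the same class of models, a generative bootstrap with the right covariate covariance is consistent if and only if it matches a single scalar.
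\end{abstract}

\section{Introduction}

The bootstrap of Efron (1979) has two well-known weaknesses. The first is irregularity. Estimators that maximize a discontinuous criterion, such as the maximum score estimator of Manski (1975), converge at rate $n^{1/3}$ to a non-Gaussian limit (Kim and Pollard, 1990), and the bootstrap does not reproduce that limit (Abrevaya and Huang, 2005; L\'eger and MacGibbon, 2006). Remedies include smaller resamples (Lee and Pun, 2006), resampling from a smoothed model (Patra et al., 2018), and reshaping the criterion (Cattaneo et al., 2020). Each needs a tuning parameter, and each is justified in fixed dimension.

The second weakness is dimension. The bootstrap for least squares tolerates a slowly growing number of parameters (Mammen, 1993), but it fails when that number is proportional to the sample size (El Karoui and Purdom, 2018).

Tran et al.\ (2026) proposed to address both weaknesses by resampling from a learned generative model. They proved consistency for smooth M-estimators and isotonic regression in fixed dimension, and examined higher dimensions by simulation. The case where the two difficulties meet has remained open: \emph{can an irregular estimator be bootstrapped when the dimension diverges, and how much of the data distribution must be learned to do so?}

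This paper answers the question for cube-root M-estimators with a linear index, over the whole range $p\to\infty$, $p/n\to0$. The two difficulties turn out to offset each other.
\begin{enumerate}
\item Efron's bootstrap distribution becomes Gaussian. Its center is random, but its spread is a fixed multiple $\kappa\approx1.1145$ of the true one. Recentering and dividing by $\kappa$ make it consistent (Theorem~\ref{thm:boot}).
\item Its median estimates the parameter with $34.5\%$ of the asymptotic variance of the original estimator. The same resamples give an asymptotically exact interval around it.
\item Apart from the covariance of the covariates, a generator has to learn one number (Theorem~\ref{thm:gen}). It may be far from the data distribution in every other respect.
\end{enumerate}
These statements hold for all contrasts in a subspace of dimension $p-o(p)$ and, under a conditioning assumption, for all but $o(p)$ coordinates. The constants do not depend on the loss, the covariates or the errors.

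All three results follow from the joint limit law of the estimator and its bootstrap replicates (Theorem~\ref{thm:joint}). The local criterion behaves like L\'evy's Brownian motion in $\R^p$ minus a parabola. This landscape has many well-separated near-maximizers, and a perturbation of the data moves the maximizer from one to another. We show that the replicates scatter in orthogonal directions around the maximizer of a smoothed landscape, and we compute the resulting angles.

Section~\ref{sec:frame} describes the setting and related work. Sections~\ref{sec:efron} and~\ref{sec:gen} treat Efron's bootstrap and generative bootstraps. Section~\ref{sec:proof} proves the theorems, using the lemmas of Section~\ref{sec:supp} and the cited results of Section~\ref{sec:aux}.

\section{Cube-root estimation in growing dimension}\label{sec:frame}

\subsection{A general framework}

For each $n$, let $Z_1,\dots,Z_n$ be independent copies of an observation $Z$ that includes a covariate vector $W\in\R^p$. The law of $Z$ may change with $n$, and throughout
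\[
p\to\infty,\qquad p/n\to0 .
\]
We write $W=AX$ for a nonrandom invertible matrix $A$, and put $\Sigma=AA^\top$. The Euclidean norm is $|\cdot|$, and $c_0,C$ are positive constants that do not depend on $n$.

The estimator $\hat\theta$ maximizes $\sum_i\sL(\theta,Z_i)$ over $\R^p$, and $\theta_0$ maximizes $\E\sL(\theta,Z)$. The replicates $\theta_1^*,\theta_2^*,\dots$ are computed from independent resamples of size $m$, drawn with replacement from the data. We assume
\[
m/(m+n)\to t\in(0,1).
\]
Efron's bootstrap has $m=n$ and $t=1/2$. Probability given the data is denoted by $\P^*$.

\subsection{Examples}

\begin{example}[Threshold rules]\label{ex:thr}
Let $Z=(S,V,W)$ and $\sL(\theta,Z)=S\,\one(V+W^\top\theta>0)$, with $S$ bounded. In the binary choice model $Y=\one(V+W^\top\theta_0+\varepsilon>0)$, where $\varepsilon$ has conditional median zero, the choice $S=2Y-1$ gives the maximum score estimator. The same form covers linear classification under the zero--one loss. With $S$ an inverse-probability-weighted outcome, it covers empirical welfare maximization (Kitagawa and Tetenov, 2018).
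\end{example}

\begin{example}[Mode regression; Lee, 1989]\label{ex:mode}
Let $Y=W^\top\theta_0+\varepsilon$ and $\sL(\theta,Z)=\one(|Y-W^\top\theta|\le1)$.
\end{example}

\subsection{Discussion}

The closest statistical work on these estimators in growing dimension is Mukherjee et al.\ (2021). They obtain rates of convergence for maximum score and leave inference open. Exact high-dimensional analyses of resampling are available for convex losses (El Karoui and Purdom, 2018; Clart\'e et al., 2024; Bellec and Koriyama, 2024). For generative bootstraps, Lin and Han (2026) develop an empirical process theory, and Liang and Ma (2026) treat high-dimensional least squares. Bagging of cube-root estimators was studied in fixed dimension by B\"uhlmann and Yu (2002), and aggregation by the median is due to B\"uhlmann (2003). We know of no earlier limit law for the bootstrap of a cube-root estimator in diverging dimension.

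The proofs borrow from spin glass theory. The link between fields with isotropic increments and spherical spin glasses appears in Fyodorov and Sommers (2007) and Klimovsky (2012). We use the ground state formula of Chen and Sen (2017). Their disorder chaos theorem is the model for our equation~\eqref{eq:u}, but it covers only even interactions with an analytic covariance, and our field has neither property. We therefore give a different argument, built on Subag's (2018) idea of using many nearly orthogonal replicas. Lemma~\ref{lem:few} adapts an argument of Ding et al.\ (2015). Lemma~\ref{lem:comp} is an interpolation in the style of Carmona and Hu (2006).

\section{Theory for Efron's bootstrap}\label{sec:efron}

For $h\in\R^p$, define
\[
g_h(Z)=\sL(\theta_0+A^{-\top}h,Z)-\sL(\theta_0,Z),
\]
so that $h$ shifts the index $W^\top\theta_0$ by $X^\top h$.

\begin{assumption}[Covariates]\label{as:x}
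Assume that:
\begin{enumerate}
\item $\E|X^\top v|^6\le C$ for every unit vector $v$;
\item $X^\top v_n$ converges weakly to $\cN(0,1)$ for every sequence of nonrandom unit vectors with $\|v_n\|_\infty\to0$.
\end{enumerate}
\end{assumption}

\begin{assumption}[Objective function]\label{as:l}
Assume that:
\begin{enumerate}
\item $|\sL|\le C$, and under every probability measure the class $\{\sL(\theta,\cdot):\theta\in\R^p\}$ has $L^2$ covering numbers at most $(C/\epsilon)^{Cp}$ for $0<\epsilon\le1$;
\item $\E(g_h-g_{h'})^2\le C|h-h'|$ and $\E g_h\le-c_0(|h|^2\wedge1)$ for all $h,h'$;
\item there are functions $a(X)\ge0$ and $b(X)$, with second moments at most $C$ and means $\bar a,\bar b\ge c_0$, such that, as $h,h'\to0$ and uniformly in $n$,
\begin{align*}
\E(g_h-g_{h'})^2&=\E\big[a(X)\,|X^\top(h-h')|\big]+o(|h|+|h'|),\\
\E g_h&=-\tfrac12\E\big[b(X)(X^\top h)^2\big]+o(|h|^2).
\end{align*}
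\end{enumerate}
\end{assumption}

\begin{assumption}[Estimators]\label{as:e}
The estimator and its replicates maximize their criterion sums up to an error $o_\P(n^{1/3}p^{2/3})$. Given the data, the replicates are independent and identically distributed.
\end{assumption}

Assumption~\ref{as:x} holds when $X$ has independent standardized coordinates with bounded sixth moments. One coordinate may be replaced by an intercept. Assumption~\ref{as:l} is a dimension-free version of the Kim--Pollard conditions. The functions $a$ and $b$ need no smoothness or structure.

In Example~\ref{ex:thr}, part (a) holds because halfspaces form a VC class. Let $T=V+W^\top\theta_0$ have a bounded conditional density $f(\cdot\mid X)$. Suppose that, uniformly as $s\to0$,
\[
\E[S^2\mid T=s,X]f(s\mid X)=a(X)+o(1),\qquad \E[S\mid T=s,X]f(s\mid X)=s\,b(X)+o(s),
\]
with $a,b$ bounded. Integrating over $s$ between $-X^\top h$ and $-X^\top h'$ gives the expansions in (c) and the first bound in (b).

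For a concrete case, take $X$ as above, $|A^\top\theta_0|\le C$, and $\varepsilon=\sigma(X)\varepsilon_0$. Here $V$ and $\varepsilon_0$ are standard normal and independent of each other and of $X$, and $\sigma$ is \emph{any} measurable function with values in $[c_0,C]$. The second bound in (b) then follows from the Paley--Zygmund inequality. With the same errors, Example~\ref{ex:mode} satisfies the assumptions with $a=2f_\varepsilon(1\mid X)$ and $b=-2f_\varepsilon'(1\mid X)$.

We next define the constants. The scale of the problem is
\begin{equation}\label{eq:r}
r=\Big(\frac{3\sqrt3}{4\sqrt\pi}\,\frac{\bar a}{\bar b^2}\,\frac pn\Big)^{1/3},\qquad
\sigma_n(c)=r\Big(\frac{c^\top\Sigma^{-1}c}{p}\Big)^{1/2}\quad(c\ne0).
\end{equation}
Put $\ell=t^{-1/3}$. Let $u_t\in(0,2/3)$ and $\varrho\in(0,(1+\ell^2)/3)$ be the unique solutions of
\begin{equation}\label{eq:u}
u_t\sqrt{2-2u_t}=t\,(2/3)^{3/2},\qquad \varrho\sqrt{1+\ell^2-2\varrho}=(2/3)^{3/2},
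\end{equation}
and set $\tau^2=\ell^2u_t$ and $\kappa^2=\ell^2(1-u_t)$. The triple-angle formula gives $1-u_t=\frac43\cos^2\{\frac13\arccos(-t)\}$. For Efron's bootstrap,
\[
\kappa=\frac{2^{4/3}}{\sqrt3}\cos\frac{2\pi}9\approx1.1145,\qquad\tau^2\approx0.3454,\qquad\varrho\approx0.4093 .
\]
Let $(U_0,\bar U)$ be centered Gaussian with variances $1$ and $\tau^2$ and covariance $\varrho$. For $k\ge1$, let $U_k=\bar U+\kappa\epsilon_k$, where the $\epsilon_k$ are further independent standard normal variables. Write $\Omega_{kl}=\E U_kU_l$.

\begin{definition}[Admissible contrasts]
A nonrandom sequence of nonzero vectors $c_n\in\R^p$ is \emph{admissible} if, for every $K$,
\[
\frac1{\sigma_n(c_n)}\Big(c_n^\top(\hat\theta-\theta_0),\,c_n^\top(\theta_1^*-\theta_0),\dots,c_n^\top(\theta_K^*-\theta_0)\Big)\ \text{ converges weakly to }\ (U_0,\dots,U_K).
\]
\end{definition}

\begin{theorem}[Joint limit law]\label{thm:joint}
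Let Assumptions~\ref{as:x}--\ref{as:e} hold. Put $\hat x_0=A^\top(\hat\theta-\theta_0)/r$ and $\hat x_k=A^\top(\theta_k^*-\theta_0)/r$ for $k\ge1$.
\begin{enumerate}
\item For all $k,l\ge0$, $\hat x_k^\top\hat x_l\to\Omega_{kl}$ in probability.
\item There are nonrandom subspaces $\mathcal C_n\subset\R^p$ of dimension $p-o(p)$ such that every sequence of nonzero $c_n\in\mathcal C_n$ is admissible.
\item Suppose that the correlation matrix of $\Sigma^{-1}$ has bounded operator norm. Then there are nonrandom sets $J_n$ of $p-o(p)$ indices such that the coordinate vectors $e_{j_n}$ are admissible whenever $j_n\in J_n$.
\end{enumerate}
\end{theorem}

The main result is the following consequence. Let $\bar\theta(c)$ be the median of $c^\top\theta_1^*$ under $\P^*$.

\begin{theorem}[Bootstrap consistency, cube-root estimators]\label{thm:boot}
Let Assumptions~\ref{as:x}--\ref{as:e} hold, and let $c=c_n$ be admissible, as supplied by Theorem~\ref{thm:joint}.
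\begin{enumerate}
\item The recentered and rescaled bootstrap is consistent:
\[
\sup_{s\in\R}\Big|\P^*\Big(\frac{c^\top\theta_1^*-\bar\theta(c)}{\kappa}\le s\Big)-\P\big(c^\top(\hat\theta-\theta_0)\le s\big)\Big|=o_\P(1).
\]
\item The error $\{\bar\theta(c)-c^\top\theta_0\}/\sigma_n(c)$ converges weakly to $\cN(0,\tau^2)$, and
\[
\sup_{s\in\R}\Big|\P^*\Big(\frac\tau\kappa\{c^\top\theta_1^*-\bar\theta(c)\}\le s\Big)-\P\big(\bar\theta(c)-c^\top\theta_0\le s\big)\Big|=o_\P(1).
\]
\item Let $z=\Phi^{-1}(1-\alpha/2)$. The percentile and basic bootstrap intervals of nominal level $1-\alpha$ have limiting coverage
\[
2\Phi(\kappa z/\tau)-1\qquad\text{and}\qquad2\Phi\big(\kappa z/\sqrt{4-4\varrho+\tau^2}\big)-1,
\]
respectively.
\end{enumerate}
\end{theorem}

Table~\ref{tab} evaluates these limits. The recentering in (a) cannot be dropped, because the usual root $c^\top(\theta_1^*-\hat\theta)/\sigma_n(c)$ has the random limiting center $\bar U-U_0$. The rescaling can be dropped by taking a \emph{larger} resample: $\kappa=1$ when $t=(1+2/\sqrt{27})^{-3/2}$, that is, when $m/n\approx1.588$.

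\begin{table}[ht]\centering
\caption{Limiting coverage and relative length of bootstrap intervals with $m=n$}\label{tab}\medskip
\begin{tabular}{lccc}\toprule
Interval & Nominal 90\% & Nominal 95\% & Length\\\midrule
Basic & 0.735 & 0.816 & 1.114\\
Percentile & 0.998 & 0.9998 & 1.114\\
Theorem~\ref{thm:boot}(a), around $c^\top\hat\theta$ & 0.900 & 0.950 & 1\\
Theorem~\ref{thm:boot}(b), around $\bar\theta(c)$ & 0.900 & 0.950 & 0.588\\\bottomrule
\end{tabular}
\end{table}

\begin{remark}
Symmetry can identify the admissible contrasts. Suppose that the joint law of the $\hat x_k$ is invariant under the orthogonal maps fixing a subspace $\mathcal V$ of dimension at most $p/2$. All contrasts with $A^{-1}c\perp\mathcal V$ then have the same standardized law. Some of them lie in $\mathcal C_n$, so all are admissible. For Gaussian $X$, constant $\sigma$ and an equivariant choice of maximizer, this covers every contrast in Example~\ref{ex:mode}. In the binary choice model above, it covers every contrast with $c^\top\theta_0=0$.
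\end{remark}

\begin{remark}
Without symmetry, we make no claim about the $o(p)$ exceptional directions, which may include the intercept. We also give no rate of convergence and do not address the cost of computing the maximizers.
\end{remark}

\section{Theory for generative bootstraps}\label{sec:gen}

Let a generator, fitted to the data, define a random law $\tilde\P_n$ for $Z$. Let $\tilde\theta$ be the estimator computed from $n$ independent draws from this law. We denote by $\tilde\theta_0,\tilde\Sigma,\tilde a,\tilde b,\tilde r$ the analogues of $\theta_0,\Sigma,\bar a,\bar b,r$ under $\tilde\P_n$.

\begin{assumption}[Generator]\label{as:g}
Assume that:
\begin{enumerate}
\item every subsequence has a further subsequence along which, almost surely, $\tilde\P_n$ and $\tilde\theta$ satisfy Assumptions~\ref{as:x}--\ref{as:e};
\item $\|\Sigma^{-1/2}\tilde\Sigma\Sigma^{-1/2}-I\|_{\rm op}=o_\P(1)$, and the correlation matrix of $\Sigma^{-1}$ has bounded operator norm.
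\end{enumerate}
\end{assumption}

\begin{theorem}[Generative bootstrap]\label{thm:gen}
Under Assumptions~\ref{as:x}--\ref{as:e} and~\ref{as:g},
\[
\frac1p\sum_{j=1}^p\sup_{s}\Big|\tilde\P_n(\tilde\theta_j-\tilde\theta_{0j}\le s)-\P(\hat\theta_j-\theta_{0j}\le s)\Big|=\sup_s\big|\Phi(sr/\tilde r)-\Phi(s)\big|+o_\P(1).
\]
In particular, the left side is $o_\P(1)$ if and only if $\tilde a/\tilde b^2-\bar a/\bar b^2=o_\P(1)$.
\end{theorem}

\begin{example}[A misspecified generator that is consistent]
Consider maximum score, and let $\tilde\Sigma$ satisfy Assumption~\ref{as:g}(b). The sample second moment matrix does so when $X$ is isotropic and sub-Gaussian. Generate independent $\tilde W\sim\cN(0,\tilde\Sigma)$ and $\tilde V,\tilde\varepsilon\sim\cN(0,1)$, and set $\tilde Y=\one(\tilde V+\hat s\tilde\varepsilon>0)$. Then $\tilde\theta_0=0$, $\tilde a=(2\pi)^{-1/2}$ and $\tilde b=(\pi\hat s)^{-1}$. Choose $\hat s$ so that
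\[
\tilde r=|\tilde\Sigma^{1/2}(\theta_1^*-\theta_2^*)|/(\sqrt2\,\kappa).
\]
Theorem~\ref{thm:joint}(a) gives $\tilde r/r\to1$ in probability. This bootstrap is therefore consistent in the sense of Theorem~\ref{thm:gen}, although its response does not depend on $\tilde W$ at all.
\end{example}

\section{Proofs of main theorems}\label{sec:proof}

We first fix notation. Let $\B_L$ be the ball of radius $L$ about the origin, and let ``w.h.p.'' mean with probability tending to one. A random point of a set is \emph{optimal} for a field if the field at that point is within $o_\P(1)$ of its supremum over the set. As usual, we suppress questions of measurability. Put
\[
\gamma=(27/32)^{1/4},\qquad\nu=1/t-1,\qquad\Lambda=nr^2\bar b/\gamma .
\]
Then $r\to0$, $\Lambda\asymp p/r\asymp n^{1/3}p^{2/3}$, and \eqref{eq:r} is equivalent to $nr\bar a\sqrt{2/\pi}=\Lambda^2/p$. Define
\[
\sN(x)=\frac{\E[a(X)|X^\top x|]}{\bar a\sqrt{2/\pi}},\qquad\sQ(x)=\frac{\E[b(X)(X^\top x)^2]}{\bar b}.
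\]
Assumptions~\ref{as:x} and~\ref{as:l} give $\sN(x)\le C|x|$ and $|x|^2/C\le\sQ(x)\le C|x|^2$.

A \emph{L\'evy field} is a centered Gaussian field $G$ with $G(0)=0$ and $\E\{G(x)-G(y)\}^2=|x-y|/p$. Let $\Gamma$ be the analogous field with $\sN(x-y)$ in place of $|x-y|$. It exists because $\sN$ is an $L^1$ seminorm. With independent copies $G_k$ and $\Gamma_k$, and $G_0=\Gamma_0=0$, set
\[
F_k^G(x)=G(x)+\sqrt\nu\,G_k(x)-\tfrac\gamma2|x|^2,\qquad
F_k^\Gamma(x)=\Gamma(x)+\sqrt\nu\,\Gamma_k(x)-\tfrac\gamma2\sQ(x).
\]
Let $M_0=3\gamma/2$ and $M_k=3\gamma\ell^2/2$ for $k\ge1$.

Fix $K$ and write $\bx=(x_0,\dots,x_K)$. A \emph{test statistic} is a function $\Psi$ of one of the two forms
\begin{equation}\label{eq:test}
x_k^\top x_l-\Omega_{kl},\qquad\qquad
\frac1{|J|}\sum_{j\in J}\phi\big(\sqrt p\,v_j^\top x_0,\dots,\sqrt p\,v_j^\top x_K\big)-\E\phi(U_0,\dots,U_K).
\end{equation}
Here $\phi$ is bounded and Lipschitz, and the $v_j$ are nonrandom unit vectors with $|J|\ge p/C$ and $\sum_jv_jv_j^\top\preceq CI$. By the Cauchy--Schwarz inequality, $\Psi$ is Lipschitz on bounded sets, uniformly in $n$.

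\subsection{Proof of Theorem~\ref{thm:joint}}

\step{Step 1: Truncate the weights and localize.}
Let $w_{0i}=1$. For $k\ge1$, let $w_{ki}$ be $n/m$ times the multiplicity of $Z_i$ in the $k$th resample. Since $\E e^{w_{ki}}\le C$, truncating the weights at $3\log(1/r)$ removes a total weight $O_\P(nr^3)=o_\P(\Lambda)$. From now on the weights are truncated, and $\hat x_k$ is optimal on $\R^p$ for
\[
F_{n,k}(x)=\frac1\Lambda\sum_{i=1}^nw_{ki}\,g_{rx}(Z_i).
\]
A variance calculation for multinomial counts shows that, w.h.p.,
\begin{equation}\label{eq:w}
\frac1n\sum_iw_{ki}=1+o(1),\qquad\frac1n\sum_iw_{ki}w_{li}=1+\nu\one(k=l\ge1)+o(1).
\end{equation}
The weights are independent of the data. In Steps 2 and 3, expectations are conditional on weights satisfying \eqref{eq:w}, and all bounds are uniform over such weights. Let $\Xi_k$ be $F_{n,k}$ minus its conditional mean. Since $F_{n,k}(0)=0$, Lemma~\ref{lem:emp}(b) gives $|\hat x_k|=O_\P(1)$.

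\step{Step 2: Pass to the Gaussian field $\Gamma$.}
Fix $L\ge2\ell$. We claim that, for any bounded functions $f_n$ on $\B_L^{K+1}$,
\begin{equation}\label{eq:transfer}
\E\sup_{\B_L^{K+1}}\Big\{\sum_kF_{n,k}(x_k)+f_n(\bx)\Big\}-\E\sup_{\B_L^{K+1}}\Big\{\sum_kF_k^\Gamma(x_k)+f_n(\bx)\Big\}\to0 .
\end{equation}
By Assumption~\ref{as:l}(c) and \eqref{eq:w}, the means of $F_{n,k}$ and $F_k^\Gamma$ differ by $o(1)$ on $\B_L$. By polarization, the covariances of the two families differ by $o(1/p)$.

Partition $\B_L^{K+1}$ into $e^{C_\eta p}$ cells of diameter at most $\eta$. On each cell, evaluate the centered processes at one point and replace the nonrandom part by its supremum. By Lemmas~\ref{lem:emp}(a) and~\ref{lem:gauss}(a), this changes both terms of \eqref{eq:transfer} by at most $C\sqrt{\eta\log(4L/\eta)}+o(1)$.

Now apply Lemma~\ref{lem:comp} with
\[
Y_i(\bx)=\Lambda^{-1}\sum_kw_{ki}\{g_{rx_k}(Z_i)-\E g_{rx_k}\},\qquad\beta=Bp .
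\]
Its parameters satisfy $b_*\le Cr\log(1/r)/p$, $V_*\le C/p$ and $\Delta=o(1/p)$. The resulting error is at most $C_\eta/B+o(1)$. Let $n\to\infty$, then $B\to\infty$, then $\eta\to0$. This proves \eqref{eq:transfer}.

\step{Step 3: Show that every test statistic tends to zero.}
Let $\mathcal S=\{\bx\in\B_L^{K+1}:|\Psi(\bx)|\ge\epsilon\}$. By Lemma~\ref{lem:univ} and Gaussian concentration, there is $\delta>0$ such that the second term of \eqref{eq:transfer} tends to $\sum_kM_k$ both for $f_n=0$ and for $f_n=\delta\one_{\mathcal S}$. Hence the nonnegative variable
\[
\sup_{\B_L^{K+1}}\Big\{\sum_kF_{n,k}+\delta\one_{\mathcal S}\Big\}-\sup_{\B_L^{K+1}}\sum_kF_{n,k}
\]
has expectation tending to zero. On the event $\hat\bx\in\mathcal S$, it is at least $\delta-o_\P(1)$. Therefore $\P(\hat\bx\in\mathcal S)\to0$. Letting $L\to\infty$ gives $\Psi(\hat\bx)=o_\P(1)$, which includes (a).

\step{Step 4: Deduce (b) and (c).}
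For $v=A^{-1}c/|A^{-1}c|$, the standardized errors of the contrast $c$ are $\sqrt p\,v^\top\hat x_k$. Choose Lipschitz functions $\phi_i$, bounded by one and each depending on finitely many coordinates, that determine weak convergence of sequences. Set
\[
d_n(v)=\sum_{i\ge1}2^{-i}\big|\E\phi_i\big((\sqrt p\,v^\top\hat x_k)_{k\ge0}\big)-\E\phi_i\big((U_k)_{k\ge0}\big)\big|.
\]
Fix $\epsilon>0$. For large $n$, no family of $\epsilon p$ unit vectors with $\sum_jv_jv_j^\top\preceq CI$ has $d_n(v_j)>\epsilon$ for all $j$. Otherwise, along a subsequence, a positive fraction of the family would have a discrepancy above $\epsilon/2$ for the same $\phi_i$ and with the same sign. That contradicts Step 3 for the second statistic in \eqref{eq:test}. The assertion remains true for some $\epsilon_n\to0$.

For (b), take a maximal orthonormal family with $d_n>\epsilon_n$. It has fewer than $\epsilon_np$ members, and $d_n\le\epsilon_n$ on its orthogonal complement. Let $\mathcal C_n$ be the image of that complement under $A$. For (c), use $v_j=A^{-1}e_j/|A^{-1}e_j|$. The Gram matrix of these vectors is the correlation matrix of $\Sigma^{-1}$. \qed

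\subsection{Proof of Theorem~\ref{thm:boot}}

Let $\mathcal L_n$ be the law of $c^\top(\theta_1^*-\theta_0)/\sigma_n(c)$ under $\P^*$. By the Dvoretzky--Kiefer--Wolfowitz inequality, the empirical law of $K$ standardized replicates is within expected Kolmogorov distance $CK^{-1/2}$ of $\mathcal L_n$. For fixed $K$, admissibility shows that this empirical law converges in distribution to that of $U_1,\dots,U_K$, jointly with the standardized estimator. The latter empirical law tends to $\cN(\bar U,\kappa^2)$ as $K\to\infty$. Theorem 3.2 of Billingsley (1999) therefore gives
\[
\big(c^\top(\hat\theta-\theta_0)/\sigma_n(c),\ \mathcal L_n\big)\ \text{ converges weakly to }\ \big(U_0,\ \cN(\bar U,\kappa^2)\big).
\]
Quantiles and Kolmogorov distances are continuous at nondegenerate normal laws, so (a) and (b) follow by continuous mapping. The standardized percentile and basic intervals converge to $\bar U\pm\kappa z$ and $2U_0-\bar U\pm\kappa z$. This gives (c). \qed

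\subsection{Proof of Theorem~\ref{thm:gen}}

Pass to a subsequence along which both parts of Assumption~\ref{as:g} hold almost surely. Then $(\tilde\Sigma^{-1})_{jj}/(\Sigma^{-1})_{jj}\to1$ uniformly in $j$, and the correlation matrix of $\tilde\Sigma^{-1}$ is bounded. Apply Theorem~\ref{thm:joint}(c) to the data law and to each realization of $\tilde\P_n$. For all but $o(p)$ indices $j$, the two laws being compared are uniformly within $o(1)$ of centered normal laws. The ratio of their standard deviations is $(1+o(1))\tilde r/r$. Averaging over $j$ proves the expansion. The final claim follows from \eqref{eq:r}, since $\bar a/\bar b^2$ is bounded away from zero and infinity. \qed

\section{Supporting lemmas}\label{sec:supp}

\subsection{Maximizers of correlated L\'evy fields}

Define
\[
\xi(q)=\frac{1-\sqrt{1-q}}{\sqrt2},\qquad\chi(q)=\xi''(q\vee\tfrac23)^{-1/2}.
\]
The Taylor coefficients of $\xi$ are nonnegative, and $\xi''(\frac23)=\frac32\xi'(\frac23)=\gamma^2$. The function $\chi$ is concave. It equals $1/\gamma$ on $[0,\frac23]$ and is proportional to $(1-q)^{3/4}$ on $[\frac23,1]$.

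We also need a smoothed version of $G$. Realize $G$ on the orthogonal sum of $\R^p$ and a Hilbert space with orthonormal basis $(f_i)$. Let $\bar G(\mu,s)$ be the $L^2$ limit of $k^{-1}\sum_{i\le k}G(\mu+\sqrt s f_i)$. Then $\bar G(\mu,0)=G(\mu)$, and
\begin{equation}\label{eq:cov}
\E\bar G(\mu,s)\bar G(\mu',s')=\frac1{2p}\Big\{\sqrt{|\mu|^2+s}+\sqrt{|\mu'|^2+s'}-\sqrt{|\mu-\mu'|^2+s+s'}\Big\}.
\end{equation}
Conditioning on $G$ always includes $\bar G$. Formula \eqref{eq:cov} gives four properties.
\begin{enumerate}[label=(P\arabic*)]
\item The increments of $\bar G$ have variance at most $(|\mu-\mu'|+|\sqrt s-\sqrt{s'}|)/p$. Thus $\bar G$ is equicontinuous in the sense of Lemma~\ref{lem:gauss}(a).
\item On $\{|\mu|^2=u\}$, the field $\bar G(\mu,1-u)$ has covariance $\{1-2^{-1/2}+\xi(\mu^\top\mu')\}/p$.
\item For fixed $\mu$ and $s=1-u$, the field $d\mapsto G(\mu+d)-\bar G(\mu,s)$ on $\{|d|^2=s\}$ has covariance $\{\xi(u+d^\top d')-\xi(u)\}/p$.
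\item The law of $\bar G$ is rotation invariant, and $\bar G(R\mu,R^2s)$ has the law of $\sqrt R\,\bar G(\mu,s)$ as a field.
\end{enumerate}
For functions $\zeta$ and $f$ on $[0,s]$, write
\[
\mathcal P(\zeta,s,f)=\frac12\Big\{\zeta'(0)f(0)+\int_0^s\Big(\zeta''f+\frac1f\Big)\Big\}.
\]

\begin{lemma}[Ground states]\label{lem:gs}
\begin{enumerate}
\item Let $\zeta(q)=\sum_{k\ge1}c_kq^k$, with $c_k\ge0$ and $\zeta(s)<\infty$. Let $H$ be a centered Gaussian field on $\{|x|^2=s\}$ with covariance $\{\text{\rm const}+\zeta(x^\top y)\}/p$ and increment variance at most $C|x-y|/p$. Then $\limsup\E\max H\le\mathcal P(\zeta,s,f)$ for every continuous, concave, nonincreasing $f$ that is positive on $[0,s)$.
\item $\E\max_{|x|=1}G(x)\to\mathcal P(\xi,1,\chi)=2\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta_k$ be the truncation of $\zeta$ at degree $k$. The omitted part of the field has variance $\epsilon_k^2/p$ with $\epsilon_k\to0$, and increment variance at most $C|x-y|/p$. By Dudley's bound, its expected supremum tends to zero as $k\to\infty$, uniformly in $p$. Apply Lemma~\ref{lem:cs} to $\zeta_k$ and $f+\epsilon$, and let $\epsilon\to0$. Since $\mathcal P(\zeta_k,s,f)\le\mathcal P(\zeta,s,f)$, part (a) follows.

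Direct integration gives $\mathcal P(\xi,1,\chi)=\frac23\gamma+\int_{2/3}^1\sqrt{\xi''}=2\gamma$, so only a lower bound is needed in (b). By convexity, $\xi'(q)\ge\gamma^2q$. Hence, for $\epsilon>0$ and large $k$, $\xi_k'(q)\ge(1-\epsilon)\gamma^2q$ on $[0,\frac23]$. For positive nonincreasing $f$, integration by parts gives
\[
\xi_k'(0)f(0)+\int_0^{2/3}\xi_k''f=\xi_k'(\tfrac23)f(\tfrac23)+\int_0^{2/3}\xi_k'\,d(-f)\ge(1-\epsilon)\gamma^2\int_0^{2/3}f .
\]
The arithmetic--geometric mean inequality now yields $\mathcal P(\xi_k,1,f)\ge\frac23\gamma\sqrt{1-\epsilon}+\int_{2/3}^1\sqrt{\xi_k''}$. Apply Lemma~\ref{lem:cs}, and let $k\to\infty$ and $\epsilon\to0$.
\end{proof}

The next lemma is the key step. Let $N=\lfloor\sqrt p\rfloor$ and $H_k=\sqrt t\,G+\sqrt{1-t}\,G_k$ for $k\le N$, with any $t\in(0,1)$. Fix sequences $K_p\to\infty$ and $\epsilon_p,\delta_p\to0$. A \emph{clique} is a family of $K_p$ unit vectors $(x_k)_{k\in I}$, with $I\subset\{1,\dots,N\}$, such that $H_k(x_k)\ge2\gamma-\delta_p$ and all pairwise inner products lie in an interval of length $\epsilon_p$.

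\begin{lemma}[Many replicas]\label{lem:clique}
W.h.p., uniformly over all cliques, the barycenter $\mu$ satisfies
\[
|\mu|^2=u_t+o(1),\qquad\bar G(\mu,1-u_t)\ge\sqrt{u_t\xi'(u_t)}-o(1).
\]
\end{lemma}

\begin{proof}
Define
\[
D(u)=\frac12\Big\{(1-t)\xi'(u)\chi(u)+\int_u^1\Big(\xi''\chi+\frac1\chi\Big)\Big\}.
\]
This function is continuous on $[0,1]$, with $D(1)=0$.

\step{Step 1: Bound the gain around a fixed center.}
Fix $\mu\in\B_1$, an index set $I$ of size $K_p$, a value $s=1-u\in(0,1]$, and a sequence $\epsilon_p'\to0$. Let $Y$ be the supremum of
\begin{equation}\label{eq:avg}
\frac1{K_p}\sum_{k\in I}\big\{H_k(\mu+d_k)-\sqrt t\,\bar G(\mu,s)\big\}
\end{equation}
over families with $|d_k|^2=s$ and $|d_k^\top d_l|\le\epsilon_p'$ for $k\ne l$.

By (P3), the common part $G(\mu+d)-\bar G(\mu,s)$ has the law of $g^\top d+G^\perp(d)$. Here $g\sim\cN(0,\xi'(u)I/p)$, and $G^\perp$ is independent of $g$ with covariance $\{\xi(u+q)-\xi(u)-\xi'(u)q\}/p$ at $q=d^\top d'$. The average of the $d_k$ has norm $o(1)$, so $g$ contributes $o(1)$ to $\E Y$. Up to a centered term that is free of $d_k$, the rest of each summand is a field as in Lemma~\ref{lem:gs}(a), with
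\[
\zeta(q)=\xi(u+q)-\xi(u)-t\xi'(u)q .
\]
Taking $f(q)=\chi(u+q)$ gives $\E Y\le D(u)+o(1)$.

Each summand in \eqref{eq:avg} has variance $O(1/p)$. Distinct summands have covariance $t\{\xi(u+d_k^\top d_l)-\xi(u)\}/p=o(1/p)$. The average therefore has variance $o(1/p)$. By Gaussian concentration, for any fixed $\eta,M>0$ and all large $p$,
\[
\P\{Y>D(u)+\eta\}\le e^{-Mp}.
\]
Let $1/\eta$ be an integer. A union bound shows that, w.h.p., $Y\le D(u)+\eta$ simultaneously for all $I$, all $\mu$ in an $\eta$-net of $\B_1$, and all $s\in\{\eta,2\eta,\dots,1\}$.

\step{Step 2: Apply the bound to cliques.}
For a clique with barycenter $\mu$, the vectors $d_k=x_k-\mu$ satisfy
\[
d_k^\top d_l=(1-|\mu|^2)\one(k=l)+O(\epsilon_p+1/K_p).
\]
Let $s$ be the smallest grid value with $s\ge1-|\mu|^2$. Shorten $d_k$ if $|d_k|^2>s$. Otherwise, lengthen it to $|d_k|^2=s$ by adding a vector orthogonal to all the $d_l$ and to the other added vectors. This is possible because $2K_p\le p$. Each $d_k$ moves by at most $\sqrt\eta+o(1)$, and the inner products remain $o(1)$. Move $\mu$ to the net, apply Step 1 and equicontinuity, and let $\eta\to0$. We obtain, w.h.p.\ and uniformly over cliques,
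\begin{equation}\label{eq:tap}
2\gamma\le\sqrt t\,\bar G(\mu,1-|\mu|^2)+D(|\mu|^2)+o(1).
\end{equation}

\step{Step 3: Identify the radius.}
Let $E(u)=\limsup\E\max_{|\mu|^2=u}\sqrt t\,\bar G(\mu,1-u)$. By (P2), Lemma~\ref{lem:gs}(a) applies with $\zeta=t\xi$.

Suppose $u\le2/3$. The best constant $f$ gives $E(u)\le\sqrt{tu\xi'(u)}$, while
\[
2\gamma-D(u)=\tfrac12\{t\xi'(u)/\gamma+\gamma u\}\ge\sqrt{tu\xi'(u)} .
\]
Equality holds only if $t\xi'(u)=\gamma^2u$, which is the equation \eqref{eq:u} for $u_t$.

Suppose $u>2/3$. Take $f=\chi(u)+\{\chi-\chi(u)\}/t$ on $[0,u]$. This function is concave, nonincreasing, and larger than $\chi$ on $[0,u)$. Substitution gives
\[
E(u)+D(u)\le\mathcal P(t\xi,u,f)+D(u)=2\gamma-\frac12\int_0^u\Big(\frac1\chi-\frac1f\Big)<2\gamma .
\]

Thus $E(u)+D(u)<2\gamma$ for every $u\ne u_t$. By concentration and equicontinuity, \eqref{eq:tap} fails w.h.p.\ whenever $|\mu|^2$ lies in a small enough neighborhood of such a $u$. Compactness gives $|\mu|^2=u_t+o(1)$. The second claim follows from \eqref{eq:tap}, because $2\gamma-D(u_t)=\sqrt{tu_t\xi'(u_t)}$.
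\end{proof}

For $\rho,s>0$ with $\rho^2\le2s$, call $\mu$ a \emph{$\delta$-center of type $(\rho,s)$} if
\[
|\mu|=\rho\qquad\text{and}\qquad\bar G(\mu,s)\ge\rho(8s)^{-1/4}-\delta .
\]
Since $\xi'(u)=\{8(1-u)\}^{-1/2}$, the barycenters in Lemma~\ref{lem:clique} are within $o(1)$ of $o(1)$-centers of type $(\sqrt{u_t},1-u_t)$.

\begin{lemma}[Angles between centers]\label{lem:center}
Fix two types $(\rho_i,s_i)$, and put $R_i^2=\rho_i^2+s_i$. The equation
\begin{equation}\label{eq:angle}
w\sqrt{R_1^2+R_2^2-2w}=\rho_1\rho_2(4s_1s_2)^{1/4}
\end{equation}
has a unique root $w_*\in[-\rho_1\rho_2,\rho_1\rho_2]$. For every $\eta>0$ there is $\delta>0$ such that, w.h.p., all $\delta$-centers $\mu_1,\mu_2$ of these types satisfy $|\mu_1^\top\mu_2-w_*|\le\eta$. For equal types, $w_*=\rho_1^2$, so the centers nearly coincide.
\end{lemma}

\begin{proof}
The left side of \eqref{eq:angle} increases on the stated interval, because $\rho_1\rho_2\le(R_1^2+R_2^2)/3$. It is nonpositive at $w=0$, and at least the right side at $w=\rho_1\rho_2$. Hence the root exists and is unique.

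Fix $w$, and consider $\bar G(\mu_1,s_1)+\bar G(\mu_2,s_2)$ over pairs with $|\mu_i|=\rho_i$ and $\mu_1^\top\mu_2=w$. Put $w_{ii}=\rho_i^2$, $w_{12}=w_{21}=w$, and $\xi_{ij}(q)=-\frac12(R_i^2+R_j^2-2q)^{1/2}$. By \eqref{eq:cov} and convexity of $\xi_{ij}$, the increment variance between two such pairs is
\[
\frac2p\sum_{i,j}\{\xi_{ij}(w_{ij})-\xi_{ij}(\mu_i^\top\mu_j')\}\le\frac2p\sum_{i,j}b_{ij}(w_{ij}-\mu_i^\top\mu_j'),\qquad b_{ij}=\xi_{ij}'(w_{ij}).
\]
Here $b_{ii}=(8s_i)^{-1/2}$. The matrix $(b_{ij})$ is positive semidefinite, since $R_1^2+R_2^2-2w\ge s_1+s_2\ge2\sqrt{s_1s_2}$. The right side above is therefore the increment variance of $g_1^\top\mu_1+g_2^\top\mu_2$, for Gaussian vectors with $\E g_ig_j^\top=b_{ij}I/p$.

We have $g_i^\top g_j\to b_{ij}$. The supremum of the linear field approaches $\sum_i\rho_i\sqrt{b_{ii}}$ only if both $\mu_i$ can be aligned with $g_i$. This requires $w/(\rho_1\rho_2)=b_{12}/\sqrt{b_{11}b_{22}}$, which is \eqref{eq:angle}. By the Sudakov--Fernique inequality, for $w\ne w_*$ the expected supremum of the original field stays below $\sum_i\rho_i(8s_i)^{-1/4}$ by a constant. Concentration, equicontinuity and compactness in $w$ complete the proof.
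\end{proof}

\begin{lemma}[Few near-maximizers]\label{lem:few}
Let $\delta=\delta_p\to0$. W.h.p., the set of points at which $G$ is within $\delta$ of its maximum on a fixed sphere about the origin has an $o(1)$-net of cardinality $e^{o(p)}$.
\end{lemma}

\begin{proof}
By scaling, take the unit sphere, and call the set $\mathcal M$. Let $g\sim\cN(0,I/p)$ be independent of $G$. By (P2), $G$ contains an independent linear component with coefficient $\sqrt{\xi'(0)}$. Adding $\epsilon g^\top x$ raises that coefficient to $\sqrt{\xi'(0)+\epsilon^2}$, so it raises the expected maximum by at most $C\epsilon^2$. It also raises the maximum by at least $\epsilon\sup_{\mathcal M}g^\top x-\delta$. Taking $\epsilon=\sqrt\delta$ gives $\E\sup_{\mathcal M}g^\top x\le C\sqrt\delta$.

By Markov's inequality, $\E[\sup_{\mathcal M}g^\top x\mid G]\le\delta^{1/4}$ w.h.p. Sudakov's minoration then gives a $\delta^{1/8}$-net of cardinality at most $\exp(C\delta^{1/4}p)$.
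\end{proof}

\begin{lemma}[Localization at the center]\label{lem:loc}
Let $t\in(0,1)$, $R>0$ and $H=\sqrt t\,G+\sqrt{1-t}\,G'$, with $G'$ an independent L\'evy field. Let $\mu$ maximize $\bar G(\cdot,R^2(1-u_t))$ on the sphere of radius $R\sqrt{u_t}$.
\begin{enumerate}
\item The point $\mu$ is an $o_\P(1)$-center of type $(R\sqrt{u_t},R^2(1-u_t))$.
\item Let $x$ be optimal for $H$ on the sphere of radius $R$. Let $\mathcal E\subset\B_C$ be a random set of $e^{o(p)}$ points such that $(\mathcal E,G)$ is independent of $G'$. Then $\max_{e\in\mathcal E}|e^\top(x-\mu)|=o_\P(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (P4), take $R=1$. Let $K_p=\lfloor(\log p)^{1/3}\rfloor$, and split $[-1,1]$ into $K_p$ intervals of equal length. Ramsey's theorem applies with $K_p^{K_p^2}\le N$. Thus any $N$ unit vectors include $K_p$ whose pairwise inner products lie in one interval.

By Lemma~\ref{lem:gs}(b) and concentration, the maximizers of $H_1,\dots,H_N$ contain a clique w.h.p., for a suitable $\delta_p\to0$. Lemma~\ref{lem:clique} then gives (a). Together with Lemma~\ref{lem:center}, it also shows that, w.h.p., every clique has its barycenter within $o(1)$ of $\mu$.

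For (b), fix $\eta>0$ and define
\[
f_p=\sup_{|e|\le C}\E\big[\sup\{H(y):|y|=1,\ e^\top(y-\mu)\ge\eta\}\bigm|G\big].
\]
We claim that
\begin{equation}\label{eq:slice}
\lim_{\delta\to0}\limsup_p\P(f_p>2\gamma-\delta)=0 .
\end{equation}
Suppose not. Along a subsequence, $f_p>2\gamma-o(1)$ with probability bounded away from zero. On that event choose $e=e(G)$ that nearly attains $f_p$. By concentration given $G$, w.h.p.\ each of $H_1,\dots,H_N$ exceeds $2\gamma-o(1)$ somewhere in the slice $\{e^\top(y-\mu)\ge\eta\}$. These $N$ points contain a clique. Its barycenter satisfies the same linear inequality, so it is not within $o(1)$ of $\mu$. This contradiction proves \eqref{eq:slice}.

Now condition on $(\mathcal E,G)$ and suppose $f_p\le2\gamma-\delta$. For each $e\in\pm\mathcal E$, the supremum of $H$ over the slice exceeds $2\gamma-\delta/2$ with probability at most $e^{-c_0\delta^2p}$. Since $H(x)\to2\gamma$ in probability, a union bound proves (b).
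\end{proof}

\begin{lemma}[The isotropic problem]\label{lem:iso}
Let $L\ge2\ell$. Then $\E\max_{\B_L}F_k^G\to M_k$. If each $x_k$ is optimal for $F_k^G$ on $\B_L$, then $\Psi(\bx)=o_\P(1)$ for every test statistic $\Psi$.
\end{lemma}

\begin{proof}
\step{Step 1: Find the radii.}
For $k\ge1$ we have $G+\sqrt\nu G_k=t^{-1/2}H_k$. By Lemma~\ref{lem:gs}(b), (P4), concentration and equicontinuity,
\[
\max_{|x|=R}F_k^G\to2\gamma\sqrt{R/t}-\gamma R^2/2
\]
in probability, uniformly in $R\le L$. The limit has a unique maximum $M_k$, at $R=\ell$. For $k=0$, replace $t$ and $\ell$ by $1$. After moving each point by $o_\P(1)$, we may assume that $x_0$ is optimal for $G$ on the unit sphere, and that $x_k$ is optimal for $H_k$ on the sphere of radius $\ell$.

\step{Step 2: Find the angles between replicates.}
Let $\mu$ be as in Lemma~\ref{lem:loc} with $R=\ell$, so that $|\mu|^2=\tau^2$. Fix $k\ge1$ and $l\ne k$. By Lemma~\ref{lem:few}, $x_l$ is w.h.p.\ within $o(1)$ of a set of $e^{o(p)}$ points determined by $(G,G_l)$. Lemma~\ref{lem:loc}(b), applied to this set and to $\{\mu\}$, gives
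\[
x_l^\top(x_k-\mu)=o_\P(1),\qquad\mu^\top(x_k-\mu)=o_\P(1).
\]
Hence $x_k^\top x_l\to\tau^2$ for distinct $k,l\ge1$, and $x_0^\top x_k=x_0^\top\mu+o_\P(1)$.

\step{Step 3: Find the angle between the estimator and a replicate.}
Fix $t'<1$. On an enlarged space, write $G=\sqrt{t'}\,G^\circ+\sqrt{1-t'}\,G'$ with independent L\'evy fields. Let $\mu^\circ$ be defined as $\mu$, but from $G^\circ$. On bounded sets, $|\bar G-\bar G^\circ|\le C\sqrt{1-t'}$ w.h.p. So $\mu$ is a $C\sqrt{1-t'}$-center for $G^\circ$. By Lemma~\ref{lem:center}, for any $\eta>0$ and all $t'$ close enough to $1$, we have $|\mu-\mu^\circ|\le\eta$ w.h.p.

Apply Lemma~\ref{lem:loc} to $(G^\circ,G')$, with parameter $t'$, radius $1$ and $\mathcal E=\{\mu^\circ\}$. It gives $x_0^\top\mu^\circ=\mu'^\top\mu^\circ+o_\P(1)$, where $\mu'$ is an $o_\P(1)$-center of type $(\sqrt{u_{t'}},1-u_{t'})$ for $G^\circ$. By \eqref{eq:u}, the quantity $\rho^2\sqrt{2s}$ equals $t'(2/3)^{3/2}$ for this type. For the type of $\mu^\circ$ it equals $\ell^3t(2/3)^{3/2}=(2/3)^{3/2}$. Lemma~\ref{lem:center} shows that $\mu'^\top\mu^\circ$ converges to the root in $(0,(1+\ell^2)/3)$ of
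\[
w\sqrt{1+\ell^2-2w}=\sqrt{t'}\,(2/3)^{3/2}.
\]
Letting $t'\to1$ gives $x_0^\top\mu\to\varrho$. Thus the Gram matrix of $\bx$ converges to $\Omega$.

\step{Step 4: Show that projections are Gaussian.}
Let $\Psi$ be the second statistic in \eqref{eq:test}, and let $O$ be a uniformly random rotation. For a fixed bounded tuple $\mathbf y$, Lemma~\ref{lem:gauss}(d) gives
\[
\P\{|\Psi(O\mathbf y)-\E\Psi(O\mathbf y)|>\epsilon\}\le2e^{-c_0\epsilon^2p}.
\]
Choose $\delta_p\to0$ so that, w.h.p., $\bx$ lies in the product $\mathcal M$ of the sets of $\delta_p$-near-maximizers on the respective spheres. By Lemma~\ref{lem:few} and a union bound, $\Psi(O\mathbf y)-\E_O\Psi(O\mathbf y)=o_\P(1)$ uniformly over $\mathbf y\in\mathcal M$. The set $O\mathcal M$ has the same law as $\mathcal M$, and $\E_O\Psi(O\mathbf y)$ is rotation invariant in $\mathbf y$. Therefore $\Psi(\bx)-\E_O\Psi(O\bx)=o_\P(1)$.

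Finally, $\sqrt p\,O^\top v_j$ is uniform on the sphere of radius $\sqrt p$, so its projections on the $x_k$ are asymptotically normal with covariance equal to the Gram matrix of $\bx$. Steps 1--3 then give $\E_O\Psi(O\bx)=o_\P(1)$.
\end{proof}

\subsection{Non-Gaussian covariates and heteroskedasticity}

\begin{lemma}[Approximate isotropy]\label{lem:dict}
There are sets $\mathcal D_n$ of at most $2p$ unit vectors with the following property. If $|y_n|\le C$ and $\max_{e\in\mathcal D_n}|e^\top y_n|\to0$, then $\sN(y_n)=|y_n|+o(1)$ and $\sQ(y_n)=|y_n|^2+o(1)$.
\end{lemma}

\begin{proof}
Call a unit vector $v$ \emph{$\epsilon$-bad} if $|\sN(v)-1|>\epsilon$ or $|\sQ(v)-1|>\epsilon$. Let $\psi(s)$ denote $|s|$ or $s^2$. Assumption~\ref{as:x} and the Cram\'er--Wold device imply the following. For each $\delta>0$ there is $\eta>0$ such that, for large $n$ and all unit vectors $v,v'$ with $\|v\|_\infty,\|v'\|_\infty,|v^\top v'|\le\eta$,
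\[
|\E\psi(X^\top v)-\E\psi(U_0)|\le\delta,\qquad|\mathrm{Cov}\{\psi(X^\top v),\psi(X^\top v')\}|\le\delta .
\]
Take $\delta$ to be a small multiple of $\epsilon^2$. Consider any $k$ $\epsilon$-bad vectors that satisfy these constraints pairwise. For at least $k/4$ of them, the same one of $\mathrm{Cov}\{a(X),|X^\top v|\}$ and $\mathrm{Cov}\{b(X),(X^\top v)^2\}$ has the same sign and modulus at least $\epsilon/C$. Summing and applying the Cauchy--Schwarz inequality gives $k\epsilon\le C\sqrt{k+\delta k^2}$. Hence $k\le C/\epsilon^2$.

Take a maximal such family. A unit vector whose inner products with this family and with the coordinate vectors are all at most $\eta$ in modulus is not $\epsilon$-bad. Let $\mathcal D_n$ consist of the coordinate vectors and the families for $\epsilon=1,\frac12,\dots,1/k_n$, with $k_n\to\infty$ slowly. Homogeneity of $\sN$ and $\sQ$ completes the proof.
\end{proof}

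\begin{lemma}[Universality]\label{lem:univ}
Let $L\ge2\ell$. Then $\E\max_{\B_L}F_k^\Gamma\to M_k$. For every test statistic $\Psi$ and every $\epsilon>0$,
\[
\limsup_n\,\E\sup\Big\{\sum_kF_k^\Gamma(x_k):\bx\in\B_L^{K+1},\ |\Psi(\bx)|\ge\epsilon\Big\}<\sum_kM_k .
\]
\end{lemma}

\begin{proof}
\step{Step 1: Compare $\Gamma$ with $G$ on spread-out vectors.}
For a large constant $L'\ge L$, let
\[
\mathcal Y=\{y\in\B_{L'}:\max_{e\in\mathcal D_n}|e^\top y|\le p^{-1/4}\}.
\]
By Lemma~\ref{lem:dict}, on $\mathcal Y$ the means of $F_k^\Gamma$ and $F_k^G$ differ by $o(1)$, and their covariances differ by $o(1/p)$. The Gaussian case of Lemma~\ref{lem:comp}, applied on nets, shows that for any sets $\mathcal S_n\subset\mathcal Y^{K+1}$,
\begin{equation}\label{eq:gg}
\E\sup_{\mathcal S_n}\sum_kF_k^\Gamma-\E\sup_{\mathcal S_n}\sum_kF_k^G\to0 .
\end{equation}
The same holds for a single field. A uniformly rotated bounded vector lies in $\mathcal Y$ w.h.p. By rotation invariance of $F^G_k$ and Lemma~\ref{lem:iso}, the expected suprema of $F_k^G$ over $\mathcal Y$ and over $\mathcal Y\cap\B_L$ both tend to $M_k$. The same is therefore true for $F_k^\Gamma$.

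\step{Step 2: Show that optimal points are spread out.}
Write $\sQ(x)=x^\top\mathbf Bx$. We decompose $x\in\B_L$ by matching pursuit (Mallat and Zhang, 1993), starting from $z=0$ and an empty list. While some $e\in\mathcal D_n$ has $|e^\top(x-z)|>p^{-1/4}$, add $\mathbf B^{-1}e$ to the list, and let $z$ be the $\mathbf B$-orthogonal projection of $x$ on the span of the list. Each step lowers $\sQ(x-z)$ by at least $p^{-1/2}/C$, so there are at most $C\sqrt p$ steps. We obtain
\[
x=y+z,\qquad y\in\mathcal Y,\qquad\sQ(x)=\sQ(y)+\sQ(z).
\]
The possible values of $z$ have a $p^{-1}$-net of cardinality $\exp\{O(\sqrt p\log p)\}$.

Put $\Gamma^{(k)}=\Gamma+\sqrt\nu\Gamma_k$. This field has stationary increments. Hence, for fixed $z$, the variable $\sup_{y\in\mathcal Y}\{\Gamma^{(k)}(z+y)-\frac\gamma2\sQ(y)\}$ has mean $M_k+o(1)$. Concentration, a union bound over the net, and equicontinuity give, w.h.p.,
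\[
F_k^\Gamma(x)\le M_k-\tfrac\gamma2\sQ(z)+o(1)\qquad\text{for all }x\in\B_L .
\]
With Step 1, this proves the first claim. It also shows that every optimal point for $F_k^\Gamma$ is within $o_\P(1)$ of $\mathcal Y$.

\step{Step 3: Conclude.}
Suppose that the second claim fails. Along a subsequence, the constrained maximizer then has optimal components. By Step 2 and the Lipschitz property of $\Psi$, the expected supremum of $\sum_kF_k^\Gamma$ over $\mathcal S_n=\mathcal Y^{K+1}\cap\{|\Psi|\ge\epsilon/2\}$ tends to $\sum_kM_k$. By \eqref{eq:gg} and concentration, $\mathcal S_n$ contains a tuple that is optimal for the fields $F_k^G$ on $\B_{L'}$. This contradicts Lemma~\ref{lem:iso}.
\end{proof}

\subsection{The empirical criterion}

\begin{lemma}[Modulus and rate]\label{lem:emp}
Condition on truncated weights satisfying \eqref{eq:w}.
\begin{enumerate}
\item Uniformly over $1\le L\le2/r$ and $r\le\eta\le L$,
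\[
\E\sup\{|\Xi_k(x)-\Xi_k(y)|:x,y\in\B_L,\ |x-y|\le\eta\}\le C\sqrt{\eta\log(4L/\eta)}+o(1).
\]
\item $\lim_{L\to\infty}\limsup_n\P\{\sup_{|x|>L}F_{n,k}(x)\ge-1\}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Assumption~\ref{as:l}, $\Xi_k(x)-\Xi_k(y)$ has variance at most $C|x-y|/p$. Its independent summands are bounded by $Cr\log(1/r)/p$. Chain along nets of $\B_L$ with mesh $\eta_j=2^{-j}\eta$, stopping when $\eta_j\le r$. There are $O(\log(1/r))$ levels, and level $j$ has at most $(6L/\eta_j)^{2p}$ links. By Bernstein's maximal inequality, that level contributes at most
\[
C\sqrt{\eta_j\log(4L/\eta_j)}+Cr\log^2(1/r).
\]
The sum over levels has the required size.

The remaining increments have $|x-y|\le r$, and so $\E(g_{rx}-g_{ry})^2\le Cr^2$. By convexity and Jensen's inequality, weights in $[0,3\log(1/r)]$ multiply the expected supremum of a centered empirical process by at most $3\log(1/r)$. Lemma~\ref{lem:vc} bounds the remainder by
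\[
\frac{C\log(1/r)}\Lambda\Big\{r\sqrt{np\log(1/r)}+p\log(1/r)\Big\}\le C\sqrt r\log^2(1/r).
\]
This proves (a).

For (b), the mean of $F_{n,k}(x)$ is at most $-(|x|^2\wedge r^{-2})/C$. On a shell $L<|x|\le2L\le2/r$ with $L$ large, part (a) and Markov's inequality bound the probability by $C\sqrt L/L^2$. These bounds are summable over dyadic $L$. For $|x|>1/r$, Lemma~\ref{lem:vc} gives $\E\sup_{\R^p}|\Xi_k|\le Cr^{-1/2}\log(1/r)=o(r^{-2})$.
\end{proof}

\begin{lemma}[Comparison of maxima]\label{lem:comp}
Let $\mathcal A$ be a finite set and $f:\mathcal A\to\R$. Let $Y_1,\dots,Y_n$ be independent centered vectors in $\R^{\mathcal A}$, with $\|Y_i\|_\infty\le b_*$ and $\sum_i\max_\alpha\E Y_i(\alpha)^2\le V_*$. Let $\mathcal G$ be a centered Gaussian vector whose covariances differ from those of $\sum_iY_i$ by at most $\Delta$. For $0<\beta\le1/b_*$,
\[
\Big|\E\max\Big(f+\sum_iY_i\Big)-\E\max(f+\mathcal G)\Big|\le\frac{\log|\mathcal A|}\beta+\beta\Delta+C\beta^2b_*V_* .
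\]
If $\sum_iY_i$ is replaced by a centered Gaussian vector, the bound holds for all $\beta>0$ without the last term.
\end{lemma}

\begin{proof}
Take $\mathcal G$ independent of the $Y_i$, and let
\[
\varphi(s)=\beta^{-1}\E\log\sum_\alpha\exp\Big\{\beta\Big(f+\sqrt s\sum_iY_i+\sqrt{1-s}\,\mathcal G\Big)(\alpha)\Big\}.
\]
Replacing a maximum by this smooth maximum adds between $0$ and $\beta^{-1}\log|\mathcal A|$. It therefore suffices to bound $\varphi'$. Let $\langle\cdot\rangle$ be the associated Gibbs average, over independent copies $\alpha,\alpha'$. Then
\[
2\varphi'(s)=s^{-1/2}\sum_i\E\langle Y_i\rangle-(1-s)^{-1/2}\E\langle\mathcal G\rangle .
\]
Let $C_{\mathcal G}$ and $C_i$ be the covariance kernels of $\mathcal G$ and $Y_i$. Gaussian integration by parts gives
\[
\E\langle\mathcal G\rangle=\beta\sqrt{1-s}\,\E\langle C_{\mathcal G}(\alpha,\alpha)-C_{\mathcal G}(\alpha,\alpha')\rangle .
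\]
Let $\langle\cdot\rangle_i$ be the Gibbs average with $Y_i$ omitted, and put $V_i=\max_\alpha\E Y_i(\alpha)^2$. As a function of $\theta\in[0,1]$, the ratio $\langle Y_ie^{\theta\beta Y_i}\rangle_i/\langle e^{\theta\beta Y_i}\rangle_i$ has second derivative at most $C\beta^2b_*\langle Y_i^2\rangle_i$ in modulus. Expanding at $\theta=0$ and using independence,
\[
\E\langle Y_i\rangle=\beta\sqrt s\,\E\langle C_i(\alpha,\alpha)-C_i(\alpha,\alpha')\rangle_i+O(s\beta^2b_*V_i).
\]
The two Gibbs measures have density ratio $1+O(\beta b_*)$. Replacing $\langle\cdot\rangle_i$ by $\langle\cdot\rangle$ therefore costs $O(\sqrt s\,\beta^2b_*V_i)$. Summing over $i$ gives $|\varphi'|\le\beta\Delta+C\beta^2b_*V_*$. In the Gaussian case, integrate by parts in both terms.
\end{proof}

\section{Auxiliary results}\label{sec:aux}

The following results are quoted from the literature.

\begin{lemma}[Theorem 1 of Chen and Sen, 2017]\label{lem:cs}
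Let $\zeta$ be a nonlinear polynomial with nonnegative coefficients and $\zeta(0)=0$. Let $H$ be a centered Gaussian field on $\{x\in\R^p:|x|^2=s\}$ with covariance $\zeta(x^\top y)/p$. Then
\[
\lim_{p\to\infty}\E\max H=\inf_f\mathcal P(\zeta,s,f),
\]
where $f$ ranges over the positive, continuous, concave, nonincreasing functions on $[0,s]$.
\end{lemma}

In their notation, $s=1$ and $f(q)=L-\int_0^q\alpha$. Other radii follow by scaling. By rotation invariance, our random linear term is equivalent to their external field with $h^2=\zeta'(0)$. Their Theorem 1 allows odd interactions.

\begin{lemma}[Standard inequalities; Boucheron et al., 2013; Vershynin, 2018; Meckes, 2019]\label{lem:gauss}
\leavevmode
\begin{enumerate}
\item \emph{Equicontinuity.} Let a centered Gaussian field on a ball of radius $L$, in dimension at most $p+1$, have increment variance at most $C|x-y|/p$. By Dudley's bound, its expected oscillation at scale $\eta\le L$ is at most $C\sqrt{\eta\log(4L/\eta)}$. By (b), the oscillations of up to $\sqrt p+1$ such fields simultaneously obey this bound up to $o_\P(1)$.
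\item \emph{Concentration.} The supremum of a Gaussian field with arbitrary mean and variances at most $\sigma^2$ deviates from its expectation by more than $\epsilon$ with probability at most $2\exp\{-\epsilon^2/(2\sigma^2)\}$.
\item \emph{Sudakov--Fernique and Sudakov.} For centered Gaussian fields, larger increment variances give a larger expected supremum. If $g\sim\cN(0,I/p)$ and $\E\sup_{x\in\mathcal M}g^\top x\le w$, then $\mathcal M$ has an $\eta$-net of cardinality at most $\exp(Cw^2p/\eta^2)$.
\item \emph{Rotations.} A function on $SO(p)$ that is $1$-Lipschitz in the Frobenius norm deviates from its Haar mean by more than $\epsilon$ with probability at most $2e^{-c_0\epsilon^2p}$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Corollary 5.1 of Chernozhukov et al., 2014]\label{lem:vc}
Let $\mathcal F$ be a class of functions bounded by $C$, with $L^2$ covering numbers at most $(C/\epsilon)^{Cp}$ under every probability measure. If $\sup_{\mathcal F}\E f^2\le\sigma^2\le C^2$, then, for a constant $C'$ depending only on $C$,
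\[
\E\sup_{f\in\mathcal F}\Big|\sum_{i=1}^n\{f(Z_i)-\E f\}\Big|\le C'\Big\{\sigma\sqrt{np\log(C'/\sigma)}+p\log(C'/\sigma)\Big\}.
\]
\end{lemma}

\section*{References}
{\small
\begin{list}{}{\leftmargin1.5em\itemindent-1.5em\itemsep0pt\parsep1pt}
\item Abrevaya, J. and Huang, J. (2005). On the bootstrap of the maximum score estimator. \emph{Econometrica}, 73.
\item Bellec, P. C. and Koriyama, T. (2024). Asymptotics of resampling without replacement in robust and logistic regression. arXiv:2404.02070.
\item Billingsley, P. (1999). \emph{Convergence of Probability Measures}, 2nd ed. Wiley.
\item Boucheron, S., Lugosi, G., and Massart, P. (2013). \emph{Concentration Inequalities}. Oxford University Press.
\item B\"uhlmann, P. (2003). Bagging, subagging and bragging for improving some prediction algorithms. In \emph{Recent Advances and Trends in Nonparametric Statistics}. Elsevier.
\item B\"uhlmann, P. and Yu, B. (2002). Analyzing bagging. \emph{Ann. Statist.}, 30.
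\item Carmona, P. and Hu, Y. (2006). Universality in Sherrington--Kirkpatrick's spin glass model. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 42.
\item Cattaneo, M. D., Jansson, M., and Nagasawa, K. (2020). Bootstrap-based inference for cube root asymptotics. \emph{Econometrica}, 88.
\item Chen, W.-K. and Sen, A. (2017). Parisi formula, disorder chaos and fluctuation for the ground state energy in the spherical mixed $p$-spin models. \emph{Comm. Math. Phys.}, 350.
\item Chernozhukov, V., Chetverikov, D., and Kato, K. (2014). Gaussian approximation of suprema of empirical processes. \emph{Ann. Statist.}, 42.
\item Clart\'e, L., Vandenbroucque, A., Dalle, G., Loureiro, B., Krzakala, F., and Zdeborov\'a, L. (2024). Analysis of bootstrap and subsampling in high-dimensional regularized regression. arXiv:2402.13622.
\item Ding, J., Eldan, R., and Zhai, A. (2015). On multiple peaks and moderate deviations for the supremum of a Gaussian field. \emph{Ann. Probab.}, 43.
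\item Efron, B. (1979). Bootstrap methods: another look at the jackknife. \emph{Ann. Statist.}, 7.
\item El Karoui, N. and Purdom, E. (2018). Can we trust the bootstrap in high-dimensions? The case of linear models. \emph{J. Mach. Learn. Res.}, 19.
\item Fyodorov, Y. V. and Sommers, H.-J. (2007). Classical particle in a box with random potential: exploiting rotational symmetry of replicated Hamiltonian. \emph{Nuclear Phys. B}, 764.
\item Kim, J. and Pollard, D. (1990). Cube root asymptotics. \emph{Ann. Statist.}, 18.
\item Kitagawa, T. and Tetenov, A. (2018). Who should be treated? Empirical welfare maximization methods for treatment choice. \emph{Econometrica}, 86.
\item Klimovsky, A. (2012). High-dimensional Gaussian fields with isotropic increments seen through spin glasses. \emph{Electron. Commun. Probab.}, 17.
\item Lee, M.-J. (1989). Mode regression. \emph{J. Econometrics}, 42.
\item Lee, S. M. S. and Pun, M. C. (2006). On $m$ out of $n$ bootstrapping for nonstandard M-estimation with nuisance parameters. \emph{J. Amer. Statist. Assoc.}, 101.
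\item L\'eger, C. and MacGibbon, B. (2006). On the bootstrap in cube root asymptotics. \emph{Canad. J. Statist.}, 34.
\item Liang, C. and Ma, W. (2026). Diffusion bootstrap for high-dimensional linear models. arXiv:2607.24324.
\item Lin, Z. and Han, F. (2026). Generative bootstrap processes. arXiv:2609.13471.
\item Mallat, S. and Zhang, Z. (1993). Matching pursuits with time-frequency dictionaries. \emph{IEEE Trans. Signal Process.}, 41.
\item Mammen, E. (1993). Bootstrap and wild bootstrap for high dimensional linear models. \emph{Ann. Statist.}, 21.
\item Manski, C. F. (1975). Maximum score estimation of the stochastic utility model of choice. \emph{J. Econometrics}, 3.
\item Meckes, E. (2019). \emph{The Random Matrix Theory of the Classical Compact Groups}. Cambridge University Press.
\item Mukherjee, D., Banerjee, M., and Ritov, Y. (2021). Optimal linear discriminators for the discrete choice model in growing dimensions. \emph{Ann. Statist.}, 49.
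\item Patra, R. K., Seijo, E., and Sen, B. (2018). A consistent bootstrap procedure for the maximum score estimator. \emph{J. Econometrics}, 205.
\item Subag, E. (2018). Free energy landscapes in spherical spin glasses. arXiv:1804.10576.
\item Tran, L., Ye, T., Ding, P., and Han, F. (2026). Generative modeling for the bootstrap. arXiv:2602.17052.
\item Vershynin, R. (2018). \emph{High-Dimensional Probability}. Cambridge University Press.
\end{list}}
\end{document}
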